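\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{Products of two primes in quadratic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a nonsquare integer $D$, consider the irreducible polynomials
$n^2-Dh^2$ with $h\ge 1$. We prove that for some $h$ bounded by an
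absolute constant, this polynomial is infinitely often the product of
exactly two primes. Iwaniec's theorem gives quadratic values with one
or two prime factors, but no irreducible polynomial of degree at least
2 was known for which the second case occurs infinitely often. As a
consequence, $n^2+\Delta$ has this property for a set of integers
$\Delta$ of positive lower density. We also show that the smallest gap
between the angles of the Gaussian primes of norm at most $X$ has
order $1/X$.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be an irreducible polynomial with integer coefficients,
positive leading coefficient and no fixed prime divisor. Bunyakovsky's
conjecture predicts that $P(n)$ is prime infinitely often. This is open
for every $P$ of degree at least 2, the case $n^2+1$ being one of
Landau's problems. Iwaniec~\cite{Iwa78} proved that $n^2+1$ has at most
two prime factors infinitely often, and Lemke Oliver~\cite{LO12}
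extended this to the other quadratic polynomials $P$. The sieves they
use do not detect the parity of the number of prime factors, so they do
not tell whether one factor or two factors occur infinitely often.
Recently Grimmelt, Merikoski, Pandey and Pascadi~\cite{GMPP} obtained
results on primes and on the M\"obius function along quadratic
polynomials. These hold for almost all shifts in a range that grows
with the variable, and do not concern a fixed polynomial.

\medskip

For reducible polynomials more is known. The bounded gaps theorem of
Zhang~\cite{Zha14} and Maynard~\cite{May15} says that for some
$h\ge 1$, the polynomial $n^2-h^2$ is infinitely often a product of two
primes. To our knowledge the irreducible case has remained open.

\begin{prob}\label{prob}
Is there an irreducible polynomial of degree at least 2 whose values
are infinitely often the product of exactly two primes?
\end{prob}

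We will give a positive answer. More precisely, there is an absolute
constant $H$ such that for every nonsquare integer $D$ and some
$1\le h\le H$, the equation
$$n^2-Dh^2=pp'$$
has infinitely many solutions with $p,p'$ distinct primes
(Corollary~\ref{cor:main}). As with bounded gaps, the proof does not
identify $h$. In particular it does not decide the case of $n^2+1$.

The result comes from a Maynard--Tao theorem for binary quadratic forms
$Q=ax^2+2bxy+cy^2$ with $b^2-ac=D$ fixed. Given sufficiently many
suitable integers $h_i$, we find infinitely many such forms for which
several of the values $Q(1,h_i)$ are prime (Theorem~\ref{thm:main}).
The product of two of these values has the shape $n^2-D(h_i-h_j)^2$.
Identities between the members of a tuple were used in a similar
spirit, for linear polynomials, by Goldston, Graham, Pintz and
Y{\i}ld{\i}r{\i}m~\cite{GGPY}.

To run the sieve we need the roots of $b^2\equiv D$ modulo primes to be
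equidistributed, with a power saving and under congruence conditions.
Equidistribution was proved by Duke, Friedlander and
Iwaniec~\cite{DFI95} and T\'oth~\cite{Tot00}; see also~\cite{GM25}.
Their linear and bilinear estimates stop at $X^{1/2}$ and $X^{1/3}$,
which is not enough for a power saving. We go past both limits in
Section~\ref{sec:roots}, by writing a large form as a smaller form
composed with a small matrix and averaging over this matrix.

\medskip

Rudnick and Waxman~\cite{RW19} observed that the angles of Gaussian
primes repel each other: two distinct angles of primes of norm at most
$X$ differ by at least $1/X$. The pigeonhole principle gives a gap of
size $O(\log X/X)$. We will show that their lower bound is sharp up to
a constant factor, and that for every $\ell$ some sector of angle
$O_\ell(1/X)$ contains $\ell$ such primes.

\section{Roots of quadratic congruences}\label{sec:roots}

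We fix a nonsquare integer $D$. Implied constants may depend on $D$ and
on $\eps>0$, whose value may change from line to line. We write
$e(x)=e^{2\pi\ii x}$, and $\bar x$ for a modular inverse. The number
$\rho(a)$ of solutions of $b^2\equiv D \pmod a$ is $O(a^\eps)$.

By a \emph{form} we mean $Q=[a,b,c]=ax^2+2bxy+cy^2$ with $a,b,c\in\Z$
and $b^2-ac=D$. The group $\SL_2(\Z)$ acts on forms by
$Q\mapsto Q\circ g$. If $\langle\cdot,\cdot\rangle_Q$ is the symmetric
bilinear form of $Q$, then
\begin{equation}\label{eq:id}
Q(v)Q(v')=\langle v,v'\rangle_Q^2-D\det(v,v')^2 .
\end{equation}
Since $D$ is not a square, a form has no nontrivial rational zero. In
particular $ac\neq0$, so by the divisor bound there are
$O(Y^{1+\eps})$ forms with $|b|\le Y$, for $Y\ge1$. A function of $Q$
is \emph{$q$-periodic} if it depends only on $(a,b,c)$ modulo $q$. A
\emph{window of size $N$} is the set of forms with $a\in I$ and
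$b/a\in J$, for two intervals $I\subseteq(N,2N]$ and $J\subseteq[0,1)$.

\smallskip

Let $m$ be squarefree and coprime to $2D$, and let
$\lambda^2\equiv D\pmod m$. For each prime $p\mid m$ the matrix
$\left(\begin{smallmatrix}a&b-\lambda\\
b+\lambda&c\end{smallmatrix}\right)$ has rank one modulo $p$. Its
kernel is a point $(x:y)$ of $\bP^1(\F_p)$, which we identify with
$x/y$. This defines a point $z_{m,\lambda}(Q)$ of
$\bP_m=\prod_{p\mid m}\bP^1(\F_p)$, with the following properties.
\begin{enumerate}
\item[(i)] $z_{m,\lambda}(Q)=g\,z_{m,\lambda}(Q\circ g)$ for all
$g\in\SL_2(\Z)$.
\item[(ii)] As $\lambda$ varies, $z_{m,\lambda}(Q)$ runs exactly once
through the zeros of $Q$ in $\bP_m$.
\item[(iii)] If $Q\ne Q'$ and $z_{m,\lambda}(Q)=z_{m,\lambda}(Q')$,
then $m$ divides the nonzero integer $(a-a')(c-c')-(b-b')^2$.
\end{enumerate}
Indeed, (i) holds because $\SL_2$ preserves the antisymmetric part of
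the matrix. For (ii), the kernels for $\lambda$ and $-\lambda$ are two
distinct zeros of $Q$ modulo $p$, and $Q$ has no zero if $D$ is not a
square modulo $p$. For (iii), the difference of the two matrices is
singular modulo each $p\mid m$. If it had a nonzero rational vector $v$
in its kernel, then $Q(v)=Q'(v)\ne0$ and
$\langle v,\cdot\rangle_Q=\langle v,\cdot\rangle_{Q'}$, so
\eqref{eq:id} would give $Q=Q'$.

For $u$ coprime to $m$ and $z\in\bP_m$, put $\psi_{m,u}(z)=0$ if some
coordinate of $z$ is infinite. Otherwise $z$ is a residue modulo $m$,
and we put $\psi_{m,u}(z)=e(uz/m)$.

We use two standard consequences of Weil's theorem
(see~\cite{Bom66} and \cite[Chapters 11 and 12]{IK}).
\begin{enumerate}
\item[(W1)] If a rational function $R$ over $\F_p$ has at least one and
at most $n$ poles on $\bP^1$, all simple, then the sum of $e(R(z)/p)$
over the other points of $\bP^1(\F_p)$ is $O_n(\sqrt p)$.
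\item[(W2)] Let $x$ run through an arithmetic progression with $O(y)$
terms and difference coprime to $y$. Then the sum of $e(t\bar x/y)$
over the $x$ coprime to $y$ is $O((t,y)^{1/2}y^{1/2+\eps})$.
\end{enumerate}

\medskip

We begin with the estimate that allows the modulus to exceed the size
of the forms. The combination of H\"older's inequality with Weil's
bound is due to Burgess~\cite{Bur57}, and the use of the divisor bound
to absorb the sum over moduli also appears in~\cite{GM25}. We set
$\sigma=1/576$.

\begin{theorem}\label{thm:key}
Let $q\ge1$ and $1\le M\le N^{3/2}$. For each pair $(m,\lambda)$ as
above with $m\le M$, choose an integer $u$ coprime to $m$, a window
$\cW$ of size $N$, and a $q$-periodic function $f$ with $|f|\le1$. Then
$$\sum_{m,\lambda}\Big|\sum_{Q\in\cW}f(Q)\,
\psi_{m,u}(z_{m,\lambda}(Q))\Big|\ll q^{1/16}M^{1-\sigma}N^{1+\eps}.$$
\end{theorem}

\begin{proof}
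Let $r=24$ and $L=\lceil M^{1/96}\rceil$. The Farey dissection of order
$L$ partitions $(-1,0]$ into intervals, one for each reduced fraction
$x/y\in[-1,0]$ with $1\le y\le L$, and this interval lies within
$1/(yL)$ of $x/y$. Complete $(x,y)$ to a matrix
$g=\left(\begin{smallmatrix}x&x'\\y&y'\end{smallmatrix}\right)$ of
$\SL_2(\Z)$ with $0\le y'<y$, and call the interval $I_g$. At most two
of these matrices have a given bottom row. Fix a power of two $S\le L$,
and let $\cG$ be the set of these matrices with $S\le y<2S$, so that
$|\cG|\ll S^2$. There are $O(N^\eps)$ choices of $S$, so it suffices to
bound the contribution of the forms with $-b/a\in I_g$ for some
$g\in\cG$.

For such a form $Q$ we have $|ax+by|\le a/L$. The identity
$y(ax'+by')=y'(ax+by)-a$ then gives $|ax'+by'|\le 2a/y$. So the middle
coefficient of $Q_0=Q\circ g$ is
$$\frac{(ax+by)(ax'+by')-Dyy'}{a}\ll Y,\qquad\text{where }
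Y=\frac N{SL}.$$
Hence $Q_0$ lies in a fixed set $\cB$ of $O(YN^\eps)$ forms, whose
coefficients are $O(N^2)$. By (i), the inner sum becomes
$$\sum_{Q_0\in\cB}\ \sum_{g\in\cG}c_g(Q_0)\,
\psi_{m,u}(g\,z_{m,\lambda}(Q_0)).$$
Here $c_g(Q_0)=f(Q_0\circ g^{-1})$ if $Q_0\circ g^{-1}$ lies in $\cW$
and satisfies $-b/a\in I_g$, and $c_g(Q_0)=0$ otherwise.

For fixed $(m,\lambda)$, the vector $(c_g(Q_0))_{g\in\cG}$ is
determined by $Q_0$ modulo $q$ and by the position of $Q_0\in\R^3$ with
respect to $O(|\cG|)$ planes. It therefore takes
$O(q^3|\cG|^3)=O(q^3L^6)$ values. For $z\in\bP_m$, let $T(m,\lambda,z)$
be the maximum of $|\sum_g c_g\psi_{m,u}(gz)|$ over these vectors. Let
$n(m,\lambda,z)$ be the number of $Q_0\in\cB$ with
$z_{m,\lambda}(Q_0)=z$. We have to bound $\sum nT$, where sums without
indices run over all $(m,\lambda,z)$. By (iii) and the divisor bound,
\begin{equation}\label{eq:n}
\sum n\ll MYN^\eps\qquad\text{and}\qquad\sum n^2\ll(MY+Y^2)N^\eps .
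\end{equation}

\begin{claim}\label{cl:moment}
$\sum T^{2r}\ll q^3L^6\,(M^2S^{2r}+M^{3/2}S^{4r})\,N^\eps$.
\end{claim}

Bound the maximum by a sum, expand the power and use the Chinese
remainder theorem. This gives
$$\sum T^{2r}\ll q^3L^6\sum_{g_1,\dots,g_{2r}\in\cG}\ \sum_{m,\lambda}\
\prod_{p\mid m}|K_p| .$$
Here $K_p$ is the sum of $e(u_pR(z)/p)$ over the $z\in\bP^1(\F_p)$ with
all $g_iz$ finite, $u_p$ is a nonzero residue, and
$R(z)=\sum_{i\le r}g_iz-\sum_{i>r}g_iz$.

There are $O(S^{2r})$ tuples in which every bottom row occurs at least
twice. Since $|K_p|\le p+1$, each contributes $O(M^{2+\eps})$. In any
other tuple, the bottom row of some $g_i$ differs from all the others,
and so is proportional to none of them. Let $\Delta$ be the product of
the $2r-1$ determinants that it forms with them, so that
$0<|\Delta|\le L^{4r}$. If $p\nmid\Delta$, the pole of $g_iz$ is not a
pole of any other $g_jz$. Thus $R$ has between 1 and $2r$ poles, all
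simple, and $K_p\ll\sqrt p$ by (W1). The tuple therefore contributes
$$\ll\sum_{m\le M}m^{1/2+\eps}(m,\Delta)^{1/2}\ll M^{3/2+\eps}.$$
There are $O(S^{4r})$ tuples, and Claim~\ref{cl:moment} follows.

\medskip

By H\"older's inequality, \eqref{eq:n} and Claim~\ref{cl:moment},
\begin{align*}
\sum nT&\le\Big(\sum n\Big)^{1-1/r}\Big(\sum n^2\Big)^{1/2r}
\Big(\sum T^{2r}\Big)^{1/2r}\\
&\ll N^\eps MYS^2\Big(q^3L^6\,(1+M/Y)\,(S^{-2r}+M^{-1/2})\Big)^{1/2r}.
\end{align*}
Now $YS^2=NS/L$, and $(S/L)^{2r}(S^{-2r}+M^{-1/2})\le2M^{-1/2}$. Also
$1+M/Y\ll L^2M^{1/3}$, because $N\ge M^{2/3}$. As $L^8\ll M^{1/12}$, we
obtain $\sum nT\ll MN^{1+\eps}(q^3M^{-1/12})^{1/48}$, which is the
stated bound.
\end{proof}

We now turn to Weyl sums. Fix $q\ge1$ and a $q$-periodic function $f$
with $|f|\le1$. For integers $a\ge1$ and $t$, put
$$\rho_t(a)=\sum_{Q=[a,b,c],\ 0\le b<qa}f(Q)\,e\Big(\frac{tb}{qa}\Big).$$
The summand depends only on $b$ modulo $qa$.

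We recall Gauss's parametrization of the roots. There are finitely many
classes of forms. For a representative $Q_0$, the forms $Q_0\circ g$
with $a>0$, taken modulo $b\mapsto b+a$, correspond through the first
column of $g$ to the primitive vectors with $Q_0>0$, taken modulo the
automorphs of $Q_0$. The automorphs have a fundamental sector on which
$Q_0(x,y)\asymp x^2+y^2$ (for $D>0$ this uses a solution of Pell's
equation). Cut this sector along the lines $|x|=|y|$, and rotate each
piece into $\{|x|\le y\}$ by a multiple of $\pi/2$, changing $Q_0$
accordingly. We obtain a finite list of pairs $(Q_0,\cC)$, where
$\cC\subseteq\{|x|\le y\}$ is a sector on which $Q_0(x,y)\asymp y^2$,
such that
\begin{equation}\label{eq:gauss}
\rho_t(a)=\sum_{(Q_0,\cC)}\
\sum_{\substack{(x,y)\in\cC\text{ primitive}\\Q_0(x,y)=a}}\
\sum_g f(Q_0\circ g)\,e\Big(\frac{tb}{qa}\Big).
\end{equation}
Here $g=\left(\begin{smallmatrix}x&x'\\y&y'\end{smallmatrix}\right)
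\in\SL_2(\Z)$ runs over the $q$ choices of $(x',y')$ modulo $q(x,y)$,
and $b$ is the middle coefficient of $Q_0\circ g$.

The next bound is Hooley's~\cite{Hoo63}. We include the proof to keep
track of $q$.

\begin{theorem}\label{thm:hooley}
If $t\ne0$, then $\sum_{a\le X}\rho_t(a)\ll q^3|t|X^{3/4+\eps}$.
\end{theorem}

\begin{proof}
Fix $(Q_0,\cC)$ in \eqref{eq:gauss}. Since
$(x',y')=\frac{y'}y(x,y)-\frac1y(1,0)$, we have $b=ay'/y+O(1)$. So
replacing $e(tb/qa)$ by $e(ty'/qy)$ costs $O(|t|X^\eps)$ in total.

Fix $y\ll\sqrt X$. Then $x$ runs over at most two intervals in
$[-y,y]$, and $y'$ over the residues modulo $qy$ with
$xy'\equiv1\pmod y$. Write $y=y_0y_1$, where $y_1$ is the largest
divisor of $y$ coprime to $q$. The matrix $g$ modulo $q$ depends only
on $x$ and $y'$ modulo $qy_0$. Hence the sum over $y'$ vanishes unless
$(x,y_1)=1$, and then equals $G(x)\,e(t\,\overline{qy_0x}/y_1)$, where
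$G$ has period $qy_0$ and $|G|\le q$. Split $x$ into classes modulo
$qy_0$. By (W2), the sum over $x$ is $O(q^2y_0|t|y_1^{1/2+\eps})$.
Summing over $y_1\ll\sqrt X/y_0$ gives
$O(q^2|t|X^{3/4+\eps}y_0^{-1/2})$. Finally
$\sum y_0^{-1/2}\le\prod_{p\mid q}(1-p^{-1/2})^{-1}\ll q$.
\end{proof}

Applying Theorem~\ref{thm:hooley} with $qm$, $tm$ and
$f\cdot 1_{m\mid a}$ in place of $q$, $t$ and $f$, we get
\begin{equation}\label{eq:hooley}
\sum_{a\le X,\ m\mid a}\rho_t(a)\ll m^3q^3|t|X^{3/4+\eps}.
\end{equation}
We can now treat prime moduli. We set $\delta=10^{-5}$. The reduction
of bilinear sums to linear sums follows~\cite{DFI95}.

\begin{theorem}\label{thm:primes}
If $t\ne0$, then
$\sum_{a\le X}\Lambda(a)\rho_t(a)\ll(q|t|)^3X^{1-\delta}$.
\end{theorem}

\begin{proof}
Put $P=q|t|$. Every root of $D$ modulo $mn$ has the shape $b+nj$, where
$Q=[n,b,c]$ is a form with $0\le b<n$. Since
$(b+nj)^2-D=nQ(j,1)$, we have
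$$\rho_t(mn)=\sum_{Q=[n,b,c],\ 0\le b<n}K_m(Q)\,
e\Big(\frac{t}{qm}\cdot\frac bn\Big),$$
where
$$K_m(Q)=\sum_{\substack{j \bmod qm\\ m\mid Q(j,1)}}
f\big([mn,\,b+nj,\,Q(j,1)/m]\big)\,e\Big(\frac{tj}{qm}\Big).$$

\begin{claim}\label{cl:types}
Let $M\ge1$, and let $I_m\subseteq(N,2N]$ be intervals. Let
$|\alpha_m|\le1$ and $|\beta_n|\le1$. Then
$$\sum_{m\le M}\ \sum_{n\in I_m}\alpha_m\beta_n\,\rho_t(mn)\ll
P^2M^{1-\sigma}N^{1+\eps}$$
if $M\le N^{3/2}$ and all $\beta_n$ equal $1$, and also if
$M^2\le N^{3/2}$.
\end{claim}

Consider the first case. Write $m=m_0m_1$, where $m_1$ is the product
of the primes that divide $m$ exactly once and do not divide $2DP$. The
argument of $f$ modulo $q$ depends only on $j$ and $Q$ modulo $qm_0$.
So the Chinese remainder theorem and (ii) give
\begin{equation}\label{eq:K}
K_m(Q)=f_m(Q)\sum_{\lambda}\psi_{m_1,u}(z_{m_1,\lambda}(Q)),
\end{equation}
where $u=t\,\overline{qm_0}$ is coprime to $m_1$, and $f_m$ is
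$qm_0$-periodic. The roots $j$ of $Q(j,1)$ modulo $m_0$ give distinct
roots of $D$ modulo $m_0n$. Hence
$|f_m(Q)|\le q\rho(m_0n)\ll qN^\eps$ for the forms in the sum, and we
may set $f_m=0$ on the residue classes that contain none of them.

Partial summation in $b/n$ removes the factor $e(tb/qmn)$ at the cost
of a factor $O(|t|)$, and leaves a sum over a window of size $N$. For
fixed $m_0$, Theorem~\ref{thm:key} bounds the sum over $m_1$ by
$$O\big(|t|\,q\,(qm_0)^{1/16}(M/m_0)^{1-\sigma}N^{1+\eps}\big).$$
Each $m_0$ is a squarefull number times a divisor of $2DP$, so
$\sum m_0^{-9/10}\ll P^{1/2}$. This proves the first case.

In the second case, apply the Cauchy--Schwarz inequality to the sum
over the $O(N^{1+\eps})$ forms $Q$. The square of our sum is
$$\ll N^{1+\eps}\sum_{m,m'\le M}\Big|
\sum_{\substack{Q=[n,b,c]\\n\in I_m\cap I_{m'},\ 0\le b<n}}
K_m(Q)\overline{K_{m'}(Q)}\,e(\theta b/n)\Big|,$$
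where $\theta=t/qm-t/qm'$. This time write $mm'=m_0m_1$, by the same
rule. Each prime factor of $m_1$ divides exactly one of $m$ and $m'$.
We factor $K_m$ and $K_{m'}$ as before, splitting off $(m,m_1)$ and
$(m',m_1)$ respectively. Then $K_m\overline{K_{m'}}$ has the shape
\eqref{eq:K}, with some $u$ coprime to $m_1$ and a $qm_0$-periodic
factor of size $O(q^2N^\eps)$. Each product $mm'\le M^2$ arises
$O(N^\eps)$ times. So the argument of the first case bounds the sum
over $m,m'$ by $O(P^3M^{2-2\sigma}N^{1+\eps})$. This proves
Claim~\ref{cl:types}.

\medskip

It suffices to prove the theorem when $a$ runs over an interval in
$(X,2X]$, with $X$ large. Let $U=X^{0.01}$ and $V=X^{0.58}$. On this
interval, Vaughan's identity reads
$$\Lambda=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le V}*1+
\mu_{>U}*(\Lambda_{>V}*1).$$
After partial summation, the first two terms give sums of $\rho_t(mn)$
with $m\le UV$, coefficients $O(X^\eps)$ on $m$, and $n$ in an
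interval. By \eqref{eq:hooley}, the part with $m\le U$ is
$O(P^3X^{0.79+\eps})$. In the part with $m>U$, split $n$ into ranges
$(N,2N]$ and put $M=2X/N$. In a nonempty range we have $M>U$ and
$N\gg X^{0.41}$, so $M\le N^{3/2}$.

The third term gives a bilinear sum with $m>U$ and $n>V$, with
coefficients $O(X^\eps)$. With the same notation we have $M>U$ and
$N\gg X^{0.58}$, so $M^2\le N^{3/2}$. In both situations
Claim~\ref{cl:types} gives $O(P^2X^{1+\eps}U^{-\sigma})$. Since
$\sigma/100>\delta$, the proof is complete.
\end{proof}

\section{Prime values of forms}

A finite set of integers is \emph{admissible} if, for every prime $p$,
it misses some residue class modulo $p$. Note that the integer $k$
below does not depend on $D$.

\begin{theorem}\label{thm:main}
For every $\ell\ge1$ there is an integer $k$ with the following
property. Let $D$ be a nonsquare integer, let $\{h_1,\dots,h_k\}$ be an
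admissible set, and let $\eps>0$. For all sufficiently large $X$, there
are at least $X^{1-\eps}$ forms $Q=[a,b,c]$ with $b^2-ac=D$ such that
the $k$ numbers $Q(1,h_i)$ are distinct, lie in $[X/2,2X]$, and include
at least $\ell$ primes.
\end{theorem}

\begin{proof}
For a function $G$ supported on the simplex
$\{\mathbf x\in[0,\infty)^k:\sum x_j\le1\}$, put
$$I=\int G^2\qquad\text{and}\qquad
J_i=\int\Big(\int G\,dx_i\Big)^2\prod_{j\ne i}dx_j .$$
Maynard~\cite[Proposition 4.3]{May15} proved that for large $k$, the
supremum of $\sum_iJ_i/I$ over Riemann integrable $G$ exceeds
$\log k-2\log\log k-2$. Both $I$ and $J_i$ are continuous in the $L^2$
norm. So we can fix $k$, and a smooth $G$ supported in the interior of
the simplex, such that
\begin{equation}\label{eq:maynard}
\sum_iJ_i>\frac{40\,\ell}{\delta}\,I>0 .
\end{equation}
Let $F$ be a smooth compactly supported real function on $\R^k$ with
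$F(\mathbf x)=\int_{\mathbf y\ge\mathbf x}G(\mathbf y)\,d\mathbf y$ on
$[0,\infty)^k$. From now on, implied constants may depend on all the
data except $X$ and the moduli $d$ and $q$ below.

\smallskip

Write $Q_i=Q(1,h_i)$. Composing with
$g_h=\left(\begin{smallmatrix}1&0\\h&1\end{smallmatrix}\right)$
translates all the $h_i$ by $h$, so we may assume that $h_1=0$ and
$Q_1=a$. Let $w$ be a constant larger than $|D|$ and all $|h_i-h_j|$,
and sufficiently large in terms of $k$. Put $W=4|D|\prod_{p\le w}p$.
Let $\chi_0$ be the principal character modulo $W$, and let $\chi$ be
the nonprincipal character modulo $W$ induced by the Kronecker symbol
$(4D/\cdot)$.

For each prime $p\mid W$, the form $x^2-Dy^2$ has at most two zeros in
$\bP^1(\F_p)$, and the points $(1:h_i)$ miss at least two points. The
group $\SL_2(\F_p)$ is 2-transitive on $\bP^1(\F_p)$, and $\SL_2(\Z)$
surjects onto $\prod_{p\mid W}\SL_2(\F_p)$. So there is a form $Q^*$
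equivalent to $x^2-Dy^2$ with all $Q_i^*$ coprime to $W$. Each $Q^*_i$
is primitively represented by $x^2-Dy^2$, and hence $\chi(Q_i^*)=1$.

Fix a smooth compactly supported $\Phi\ge0$ on $\R^3$ with
$\Phi(1,0,0)>0$, such that all $a+2bh_i+ch_i^2$ lie in $[1/2,2]$ on its
support. Put
$$\cI=\iint\Phi(u,v,v^2/u)\,\frac{du\,dv}{u}
=\iint_{\R^2}\Phi(x^2,xy,y^2)\,dx\,dy>0 .$$
The second expression shows that $\cI$ is unchanged under the
substitutions $g_h$. Let
$$A=\frac{2\,\cI X}{W\varphi(W)}\qquad\text{and}\qquad
\kappa=\frac{\varphi(W)}{W}L(1,\chi)>0 .$$
We write $\sum^*$ for a sum over the forms $Q\equiv Q^*\pmod W$,
weighted by $\Phi(Q/X)$.

For $d$ squarefree and coprime to $W$, let $\cQ_d$ be the set of
$\xi=[a,b,c]$ modulo $d$ with $b^2-ac\equiv D$. Let $\cQ_d^{(i)}$ be
the subset where $\xi_i=\xi(1,h_i)$ is a unit; it has $d\varphi(d)$
elements. For $p\nmid W$, every element of $\cQ_p$ represents 1 and so
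is equivalent to $x^2-Dy^2$. Hence $\SL_2(\Z/d\Z)$ is transitive on
$\cQ_d$. Put $\vartheta(n)=\log n$ if $n$ is prime and
$\vartheta(n)=0$ otherwise, and let
$$E(q)=\max_{y\le2X}\ \max_{(\alpha,q)=1}\Big|
\sum_{n\le y,\ n\equiv\alpha\,(q)}\vartheta(n)-\frac y{\varphi(q)}\Big|.$$

\begin{claim}\label{cl:level}
Let $\kappa_0=\kappa/L(2,\chi_0)\le\kappa$. For $\xi\in\cQ_d$ in
\eqref{eq:all}, and for $\xi\in\cQ_d^{(i)}$ in \eqref{eq:prime}, we
have
\begin{align}
\sideset{}{^*}\sum_{Q\equiv\xi\,(d)}1&=
\frac{\kappa_0A}{|\cQ_d|}+O(d^6X^{1-\delta}),\label{eq:all}\\
\sideset{}{^*}\sum_{Q\equiv\xi\,(d)}\vartheta(Q_i)&=
\frac{A}{|\cQ_d^{(i)}|}+O\Big(\frac{E(Wd)}d+d^6X^{1-\delta}\Big).
\label{eq:prime}
\end{align}
\end{claim}

In \eqref{eq:prime} we may assume that $Q_i=a$, after composing with
$g_{h_i}$. Let $q=Wd$, and let $f$ be the indicator function of the
prescribed class modulo $q$. Put $\gamma=1$ for \eqref{eq:all} and
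$\gamma=\Lambda$ for \eqref{eq:prime}. The higher prime powers
contribute $O(X^{1/2+\eps})$. Replacing $c$ by $b^2/a$ inside $\Phi$
costs $O(1)$ in total. Poisson summation in $b$ modulo $qa$ then turns
the sum into
$$\frac1q\sum_{t\in\Z}\ \sum_a\gamma(a)\rho_t(a)\,\phi_t(a/X),\qquad
\phi_t(u)=\frac1u\int\Phi(u,v,v^2/u)\,e\Big(-\frac{tv}{qu}\Big)dv .$$
The function $\phi_t$ is supported on $[1/2,2]$, and $\phi_t$ and
$\phi_t'$ are $O((1+|t|/q)^{-5})$. By partial summation and
Theorems~\ref{thm:hooley} and~\ref{thm:primes}, the terms with $t\ne0$
contribute $O(q^6X^{1-\delta})$. It remains to evaluate the term $t=0$.
Note that $\int\phi_0=\cI$.

Suppose that the first coefficient $\alpha$ of the prescribed class is
a unit modulo $q$. Then $\rho_0(a)=\rho(a)$ if
$a\equiv\alpha\pmod q$, and $\rho_0(a)=0$ otherwise. In
\eqref{eq:prime} this applies, and $\chi(\alpha)=1$, so $\rho(a)=2$ for
the primes $a\equiv\alpha$. Up to the error $O(X^{1/2+\eps})$ from
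prime powers, the term $t=0$ is thus
$2\cI X/(q\varphi(q))+O(E(q)/q)$. This proves \eqref{eq:prime}.

For \eqref{eq:all} we use \eqref{eq:gauss}. The matrices $g$ there
reduce to all the elements of $\SL_2(\Z/q\Z)$ with first column
$(x,y)$. Let $n_q\le q^2$ be the number of primitive vectors modulo
$q$. By M\"obius inversion, each of these classes contains
$CY/n_q+O(Y^{1/2+\eps})$ primitive vectors of $\cC$ with $Q_0\le Y$,
where $C$ depends only on $(Q_0,\cC)$. So the term $t=0$ equals
$$\cI X\sum_{(Q_0,\cC)}\frac{C}{|\SL_2(\Z/q\Z)|}
\sum_{g\in\SL_2(\Z/q\Z)}f(Q_0\circ g)+O(q^2X^{1/2+\eps}).$$
By the Chinese remainder theorem and transitivity on $\cQ_d$, this
gives \eqref{eq:all} with some constant $\kappa_0$ independent of $d$
and $\xi$.

To compute this constant take $d=1$. The term $t=0$ is then
$W^{-1}\sum_{a\equiv Q_1^*\,(W)}\rho(a)\phi_0(a/X)$. For a character
$\chi'$ modulo $W$ we have
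$$\sum_a\rho(a)\chi'(a)a^{-s}=
\frac{L(s,\chi')L(s,\chi'\chi)}{L(2s,\chi'^2)} .$$
On $\operatorname{Re}s\ge1$ the only singularities are simple poles at
$s=1$ for $\chi'=\chi_0$ and $\chi'=\chi$, each with residue
$\kappa/L(2,\chi_0)$. As $\chi(Q_1^*)=1$, the Wiener--Ikehara theorem
shows that the sum of $\rho(a)$ over $a\le Y$ with $a\equiv Q_1^*$ is
asymptotic to $2\kappa Y/(\varphi(W)L(2,\chi_0))$. This gives the value
of $\kappa_0$ and proves Claim~\ref{cl:level}.

\medskip

Let $R=X^{\delta/30}$. We use the Maynard--Tao weights
$$\nu(Q)=\Bigg(\sum_{d_1\mid Q_1,\dots,d_k\mid Q_k}
\mu(d_1)\cdots\mu(d_k)\,F\Big(\frac{\log d_1}{\log R},\dots,
\frac{\log d_k}{\log R}\Big)\Bigg)^2 ,$$
and evaluate the sieve sums by the Fourier method of~\cite{Pol14}.

\begin{claim}\label{cl:sieve}
There are constants $\eta,\eta_1,\dots,\eta_k\in[0.9,1.1]$ such that
$$\sideset{}{^*}\sum_Q\nu(Q)=
\frac{(\eta I+o(1))\,\kappa_0A}{(\kappa\log R)^{k}}
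\qquad\text{and}\qquad
\sideset{}{^*}\sum_Q\nu(Q)\vartheta(Q_i)=
\frac{(\eta_iJ_i+o(1))\,A}{(\kappa\log R)^{k-1}} .$$
\end{claim}

Expanding the square gives $O(R^{2+\eps})$ tuples $(d_j,d_j')_{j\le k}$
of squarefree integers coprime to $W$. The least common multiple $d$ of
the entries of a tuple is at most $R^2$. The conditions
$[d_j,d_j']\mid Q_j$ select at most $d^3$ classes $\xi$ modulo $d$. So
the errors $d^6X^{1-\delta}$ of Claim~\ref{cl:level} add up to
$O(R^{20+\eps}X^{1-\delta})$, which is negligible.

In the second sum $Q_i$ is a prime larger than $R^2$. So $d_i=d_i'=1$,
and only classes $\xi\in\cQ_d^{(i)}$ occur. For each $p\mid d$, some
$\xi_j$ with $j\neq i$ vanishes modulo $p$, and by \eqref{eq:id} this
leaves at most $2p$ classes modulo $p$. Each $d$ arises from at most
$4^{k\omega(d)}$ tuples, where $\omega(d)$ is the number of prime
factors of $d$. The remaining errors are therefore
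$$\ll\sum_{d\le R^2}\mu^2(d)\,(2\cdot4^k)^{\omega(d)}E(Wd)\ll
X(\log X)^{-k-1}.$$
The last step uses the Cauchy--Schwarz inequality, the trivial bound
$E(q)\ll X\log X/q$, and the Bombieri--Vinogradov theorem
\cite[Theorem 17.1]{IK}, which gives
$\sum_{q\le X^{1/3}}E(q)\ll_BX(\log X)^{-B}$ for every $B$.

We now evaluate the main term of the first sum. Write
$F(\mathbf x)=\int\widehat F(\mathbf y)\,
e^{-\sum_j(1+\ii y_j)x_j}\,d\mathbf y$ with $\widehat F$ rapidly
decreasing. Put $s_j=(1+\ii y_j)/\log R$ and
$s_j'=(1+\ii y_j')/\log R$. The main term is
$$\kappa_0A\iint\widehat F(\mathbf y)\widehat F(\mathbf y')
\prod_{p\nmid W}E_p\;d\mathbf y\,d\mathbf y',$$
where $E_p$ is the average over $\xi\in\cQ_p$ of
$\prod_{j:\,\xi_j=0}(1-p^{-s_j})(1-p^{-s_j'})$.

If $\chi(p)=-1$, then $\xi$ has no zeros. If $\chi(p)=1$, then by
2-transitivity its zeros form a uniformly random pair of points of
$\bP^1(\F_p)$. The points $(1:h_j)$ are distinct. Hence, uniformly when
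all $s_j,s_j'$ have nonnegative real part,
\begin{equation}\label{eq:euler}
E_p=1-\frac{1+\chi(p)}p\sum_j\big(p^{-s_j}+p^{-s_j'}-p^{-s_j-s_j'}\big)
+O_k(p^{-2}).
\end{equation}
With $Z(s)=L(1+s,\chi_0)L(1+s,\chi)$, it follows that
$$\prod_{p\nmid W}E_p=\eta(\mathbf s,\mathbf s')
\prod_j\frac{Z(s_j+s_j')}{Z(s_j)Z(s_j')},$$
where $\eta(\mathbf s,\mathbf s')$ is a product over $p>w$ of factors
$1+O_k(p^{-2})$. This product is bounded and continuous on the same
region, and $\eta=\eta(\mathbf 0,\mathbf 0)$ lies in $[0.9,1.1]$ since
$w$ is large. The whole Euler product is $(\log R)^{O(1)}$, so we may
restrict to $|y_j|,|y_j'|\le\sqrt{\log R}$. In this range we use
$Z(s)\sim\kappa/s$ as $s\to0$. The double integral becomes
$$(\kappa\log R)^{-k}\Bigg(\eta\iint\widehat F(\mathbf y)
\widehat F(\mathbf y')\prod_j
\frac{(1+\ii y_j)(1+\ii y_j')}{2+\ii y_j+\ii y_j'}\,
d\mathbf y\,d\mathbf y'+o(1)\Bigg).$$
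Differentiating the formula for $F$ shows that the last integral equals
$\int_{[0,\infty)^k}(\partial_1\cdots\partial_kF)^2=I$.

For the second sum, $\kappa_0A$ is replaced by $A$, the function $F$ is
restricted to $x_i=0$, and $\xi$ is uniform in $\cQ_p^{(i)}$. When
$\chi(p)=1$, its zeros now form a uniformly random pair avoiding
$(1:h_i)$. So \eqref{eq:euler} still holds, with the sum taken over
$j\ne i$. The mixed derivative of $F$ in the other $k-1$ variables at
$x_i=0$ is $\pm\int G\,dx_i$, so the same computation gives $J_i$. This
proves Claim~\ref{cl:sieve}.

\medskip

By Claim~\ref{cl:sieve} and $\kappa_0\le\kappa$,
$$\sideset{}{^*}\sum_Q\nu(Q)\Big(\sum_i\vartheta(Q_i)-\ell\log2X\Big)
\ge\frac{A}{(\kappa\log R)^{k-1}}
\Big(0.9\sum_iJ_i-\frac{33\,\ell}{\delta}I+o(1)\Big).$$
By \eqref{eq:maynard}, the right-hand side is $\gg X(\log X)^{1-k}$. A
term on the left is positive only if at least $\ell$ of the $Q_i$ are
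prime, and every term is $O(X^{\eps/2})$ by the divisor bound. So there
are at least $X^{1-\eps}$ such forms. Finally, if $Q_i=Q_j$ with
$i\ne j$, then \eqref{eq:id} gives $n^2-Q_i^2=D(h_i-h_j)^2\ne0$ for
some integer $n$. This is impossible for large $X$.
\end{proof}

We can now answer Problem~\ref{prob}.

\begin{corollary}\label{cor:main}
There is an absolute constant $H$ such that for every nonsquare integer
$D$, there is an integer $1\le h\le H$ for which $n^2-Dh^2$ is the
product of two distinct primes for infinitely many $n$.
\end{corollary}

\begin{proof}
Take $\ell=2$ in Theorem~\ref{thm:main}, the admissible set given by
$h_i=i\cdot k!$, and $H=k\cdot k!$. For every large $X$ we obtain a
form $Q$ and indices $i<j$ such that $Q(1,h_i)$ and $Q(1,h_j)$ are
distinct primes in $[X/2,2X]$. By \eqref{eq:id} their product is
$n^2-Dh^2$ for some integer $n$, with $h=h_j-h_i$. One value of $h$
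occurs for arbitrarily large $X$.
\end{proof}

Apply Corollary~\ref{cor:main} to $D=-s$ for each squarefree $s\ge1$.
The resulting integers $sh^2$ are pairwise distinct, and $sh^2\le sH^2$.
This gives the following.

\begin{corollary}
The positive integers $\Delta$ for which $n^2+\Delta$ is infinitely
often the product of two distinct primes have lower density at least
$6/(\pi^2H^2)$.
\end{corollary}

\section{Angles of Gaussian primes}

Recall that two distinct angles of Gaussian primes of norm at most $X$
differ by at least $1/X$ \cite[Lemma 2.1]{RW19}. We conclude by showing
that this is the right order of magnitude, even for clusters of any
fixed size.

\begin{theorem}
For every $\ell\ge2$ there is a constant $C_\ell$ such that for all
sufficiently large $X$, some sector of angle $C_\ell/X$ contains $\ell$
Gaussian primes whose norms are distinct primes in $[X/4,X]$.
\end{theorem}

\begin{proof}
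Apply Theorem~\ref{thm:main} with $D=-1$, with $h_i=i\cdot k!$, and
with $X/2$ in place of $X$. The form $Q$ that we obtain takes a
positive value, so it is positive definite, and it is therefore
equivalent to $x^2+y^2$. Hence $Q(x,y)=|xv+yv'|^2$ for some
$v,v'\in\Z[\ii]$ with $\operatorname{Im}(\bar vv')=1$, where the bar
now denotes complex conjugation. Put $\pi_i=v+h_iv'$. The norms
$|\pi_i|^2=Q(1,h_i)$ are distinct and lie in $[X/4,X]$, and at least
$\ell$ of them are prime. Since
$\operatorname{Im}(\bar\pi_i\pi_j)=h_j-h_i$, we have
$$|\sin(\arg\pi_j-\arg\pi_i)|=\frac{|h_j-h_i|}{|\pi_i||\pi_j|}
\le\frac{4k\cdot k!}{X}.$$
After changing the signs of some of the $\pi_i$, they all lie in a
sector of angle $O_\ell(1/X)$.
\end{proof}

\end{document}
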